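# Polynomial bounds for the finiteness principle and for linear extension in $C^{m-1,1}(\mathbb R^n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D=\binom{m+n-1}{n}$. The best known bounds for the constant in Fefferman's finiteness principle, and for the norm of a linear extension operator from an arbitrary subset of $\mathbb R^n$, are exponential in a power of $D$. We improve them to $m^{O(m)}D^4$ and $m^{O(m)}D^{13/2}$, and prove lower bounds $c_mD^{1/2}$ and $c_mD^{1/8}$. We also prove the finiteness principle with $2^D$ points and constant $D^{O(m)}$, which settles a conjecture of Carruth, Frei-Pearson, Israel and Klartag.

## 1. Results

Fix $m\ge2$ and $n\ge1$. Let $\mathcal P$ be the $D$-dimensional space of polynomials on $\mathbb R^n$ of degree less than $m$. As in [CFI], we use the seminorm
$$\|F\|=\sup_{x\ne y}\frac1{|x-y|}\Big(\sum_{|\alpha|=m-1}|\partial^\alpha F(x)-\partial^\alpha F(y)|^2\Big)^{1/2}.$$
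For $E\subset\mathbb R^n$ and $f:E\to\mathbb R$, put
$$\|f\|_E=\inf\{\|F\|:F\in C^{m-1,1}(\mathbb R^n),\ F|_E=f\},\qquad \|f\|_{(k)}=\sup_{S\subset E,\ \#S\le k}\|f|_S\|_S .$$

### Previous results

Fefferman [F1] proved the finiteness principle $\|f\|_E\le C^\#\|f\|_{(k^\#)}$, conjectured by Brudnyi and Shvartsman, with constants depending only on $m$ and $n$. In [F2] he constructed bounded linear extension operators. His constants are doubly exponential in $D$. Bierstone–Milman [BM] and Shvartsman [S2] showed that one can take $k^\#=2^D$, without improving $C^\#$.

The best general bounds I know of are due to Carruth, Frei-Pearson and Israel [CFI]. They bound $k^\#$, $C^\#$ and the operator norm by $\exp(\operatorname{poly}(D))$, and indicate that $\exp(O(D^8))$ suffices in the finiteness principle. For $m=2$, Shvartsman [S1] obtained the optimal $k^\#=3\cdot2^{n-1}$, with $C^\#=e^{O(n)}$ according to [CFI]. When full jets are prescribed instead of values, Chang [Ch] obtained a linear operator of norm $O_m(n^{5m/2})$.

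It was conjectured in [CFIK], and asked again in [CFI], that $k^\#=2^D$ and $C^\#=\exp(\operatorname{poly}(D))$ can be achieved simultaneously.

In the other direction, Fefferman and Klartag [FK] proved that $C^\#\ge1+c_0$ for every $k^\#$ when $m=n=2$. The authors of [CFI] ask for a lower bound that grows with $n$ or $m$.

### New results

Throughout, $C$ denotes an absolute constant whose value may change from line to line.

**Theorem 1.** *Let $E\subset\mathbb R^n$ be arbitrary.*

*(a) There is $k_0=k_0(D)\le\exp(CD\log^2D)$ such that every $f:E\to\mathbb R$ satisfies*
$$\|f\|_E\le m^{Cm}D^4\,\|f\|_{(k_0)}.$$

*(b) Every $f:E\to\mathbb R$ satisfies*
$$\|f\|_E\le D^{Cm}\,\|f\|_{(2^D)}.$$

*(c) There is a linear map $T:C^{m-1,1}(E)\to C^{m-1,1}(\mathbb R^n)$ with $Tf|_E=f$ and*
$$\|Tf\|\le m^{Cm}D^{13/2}\,\|f\|_E.$$

For fixed $m$, all three constants are polynomial in $n$. Since $m\le D$, they are at most $\exp(CD\log D)$ for all $m$ and $n$. In particular, (b) proves the conjecture of [CFIK].

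**Theorem 2.** *For each $m\ge2$ there is $c_m>0$ such that the following hold for all $n\ge m$.*

*(a) For every $k$ there are a finite $E\subset\mathbb R^n$ and $f:E\to\mathbb R$ with $\|f\|_{(k)}\le1$ and $\|f\|_E\ge c_mD^{1/2}$.*

*(b) There is a finite $E\subset\mathbb R^n$ for which every linear extension operator has norm at least $c_mD^{1/8}$.*

Thus, for fixed $m$, both optimal constants lie between two absolute positive powers of $D$. I do not determine the sharp exponents, or whether the factor $m^{Cm}$ is needed.

### Method

We transfer the problem to a tree whose vertices are chains of balls. We solve it there (§§3–5), and return to $\mathbb R^n$ with one product of partitions of unity over all scales (§6). The losses at different scales then add, whereas in the earlier inductions they multiply.

The use of Helly's theorem in Proposition 4 follows [F1]. Reductions to trees appear in [BM] and [FS], and the basic reweighting step in Proposition 5 comes from [BM]. Approximate ideals and dilation orbits are central in [CFIK] and [CFI], and the use of exterior powers to study these orbits comes from [CFI].

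We write $A\lesssim B$ for $A\le m^{Cm}B$.

## 2. The tree

### Norms on polynomials

Let $J_xF\in\mathcal P$ be the Taylor polynomial of $F$ at $x$. Write $|\nabla^jF|$ for the Hilbert–Schmidt norm of the tensor of $j$-th derivatives. Define
$$|P|_{x,r}^2=\sum_{|\alpha|<m}r^{2(|\alpha|-m)}\frac{|\partial^\alpha P(x)|^2}{\alpha!}.$$
On polynomials in the variable $z$, let $\partial_h=h\cdot\nabla$ and $\mathcal N_x=(z-x)\cdot\nabla$. For the Euclidean norm $|\cdot|_{x,r}$, the operator $\mathcal N_x$ is self-adjoint with eigenvalues $0,\dots,m-1$. Direct computation gives
$$|P|_{x,r/4}=|4^{m-\mathcal N_x}P|_{x,r},\qquad |P|_{x+h,r}=|e^{\partial_h}P|_{x,r},\tag{1}$$
$$\partial_h^*P=J_x\big(r^{-2}\,h\cdot(z-x)\,P\big),\qquad \|\partial_h\|_{\rm op}\le\sqrt m\,|h|/r.\tag{2}$$
The last bound follows from $\sum_i\partial_i^*\partial_i=r^{-2}\mathcal N_x$. For affine $q$, (2) and the product rule give
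$$|J_x(qP)|_{x,r}\le\big(|q(x)|+\sqrt m\,r|\nabla q|\big)|P|_{x,r},\qquad \|qP\|\lesssim r|\nabla q|\,|P|_{x,r}.\tag{3}$$
Taylor's formula gives $|\nabla^{m-i}(F-J_yF)(x)|\le\sqrt{(m-1)!}\,\|F\|\,|x-y|^i/i!$ for $1\le i\le m$. Hence, if $|x-y|\le r/\sqrt m$,
$$|J_xF-J_yF|_{x,r}^2\le\|F\|^2\sum_{i=1}^m\frac{(m-1)!}{(m-i)!\,m^i}\le\|F\|^2.\tag{4}$$

### Chains of balls

Until §7, $E$ is a nonempty finite set in the interior of a closed ball $B_0$ of radius $\rho_0$. Put $\rho_k=4^{-k}\rho_0$ and $r_k=10\sqrt m\,\rho_k$.

For each $k\ge1$ there are a locally finite family $\mathcal W_k$ of closed balls of radius $\rho_k$ and a nonnegative $C^m$ partition of unity $(\theta_B)_{B\in\mathcal W_k}$ on $\mathbb R^n$, with $\operatorname{supp}\theta_B\subset B$ and
$$\sum_{B\in\mathcal W_k}|\partial^\alpha\theta_B|\le(\kappa/r_k)^{|\alpha|}\quad(|\alpha|\le m),\qquad\kappa=10(m+2)\sqrt{mn}.\tag{5}$$
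Indeed, let $\beta$ be the $(m+2)$-fold convolution of $1_{[-1/2,1/2]}$. Its integer translates sum to $1$. Also $\sum_j|\beta^{(i)}(t-j)|\le2^i$ for $i\le m$, because $\beta^{(i)}$ is an $i$-th difference of a shorter convolution. Take tensor products on the lattice of mesh $2\rho_k/((m+2)\sqrt n)$.

Let $p=\lceil\log_2(D+1)\rceil$. Choose a positive multiple $N$ of $2p$ such that each ball of $\mathcal W_N$ contains at most one point of $E$.

A *vertex* of generation $k\le N$ is a sequence $v=(B_0,B_1,\dots,B_k)$ with $B_i\in\mathcal W_i$ and $B_i\cap B_{i-1}\neq\emptyset$ for $i\ge1$. The vertices form a finite tree with root $o=(B_0)$, and all leaves have generation $N$. Write $v^-$ for the parent of $v$, and $w\succeq v$ if $w$ is $v$ or a descendant of $v$.

Let $B_v$ be the last ball of $v$. Let $|\cdot|_v=|\cdot|_{y,r_k}$, where $y$ is the centre of $B_v$, and let $U_v\subset\mathcal P$ be the unit ball of this norm. By (1) and (2), moving $y$ within $B_v$ changes the norm by a factor of at most $e^{1/10}$, and
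$$2|P|_{v^-}\le|P|_v\le\Lambda|P|_{v^-},\qquad\Lambda=2\cdot4^m.\tag{6}$$
Since $2\rho_k+2\rho_{k-1}=r_k/\sqrt m$, (4) gives
$$|J_zF-J_yF|_v\le2\|F\|\qquad(z\in B_v,\ y\in B_v\cup B_{v^-}).\tag{7}$$

A *data leaf* is a leaf $w$ such that $B_w$ contains a point of $E$. Call that point $z_w$. For all other vertices, choose $z_w\in B_w$ arbitrarily.

### Fields

A *field* $\mathbf P=(P_v)$ assigns a polynomial in $\mathcal P$ to each vertex. Its *increments* are $\Delta_v\mathbf P=P_v-P_{v^-}$, and its *cost* is $\max_{v\ne o}|\Delta_v\mathbf P|_v$. It *fits* $f$ if $P_w(z_w)=f(z_w)$ at every data leaf. It is *null* if it fits $0$.

Let $[f]$ be the least cost of a field fitting $f$. Here and below, minima exist because we minimise seminorms on finite-dimensional affine spaces. By (7), the field $(J_{z_v}F)$ has cost at most $2\|F\|$. In particular, $[f]\le2\|f\|_E$.

A *field below $v$ with input $P$* is a family $(P_w)_{w\succeq v}$, with the convention $P_{v^-}=P$. Its cost includes the increment at $v$. Let $\nu_v(f,P)$ be the least cost of such a field fitting $f$.

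Then $\nu_v$ is a seminorm on $\mathbb R^E\oplus\mathcal P$. It depends only on the generation and the last ball of $v$. Also $\min_P\nu_v(f,P)\le[f]$, with equality for $v=o$. Put
$$\nu_v(P)=\nu_v(0,P),\qquad\sigma_v=\{P:\nu_v(P)\le1\}.$$
Using the zero field, and summing increments with (6), we obtain
$$U_v\subset\sigma_v\subset\sigma_w+2U_v\qquad(w\succeq v).\tag{8}$$

## 3. Rank and age

For a symmetric convex set $\sigma\subset\mathcal P$, let $\operatorname{rk}_v\sigma$ be the least dimension of a subspace $H$ with $\sigma\subset H+4U_v$.

**Lemma 3.** *Let $v\prec w$. Suppose that the symmetric convex sets $\sigma,\sigma'$ and the subspace $H$ satisfy*
$$\sigma\subset\sigma'+2U_v,\qquad U_w\subset\sigma'\subset H+4U_w.$$
*Then $\operatorname{rk}_v\sigma\le\dim H$. If equality holds, and $u\preceq w$ lies $t\ge2$ generations below $v$, then*
$$H\cap U_u\subset5\cdot2^{-t}\sigma'.$$

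*Proof.* The first claim follows from $4U_w\subset2U_v$.

For the second, put $K=H\cap(\sigma'+4U_w)$. Then $K\subset5\sigma'$ and $\sigma'\subset K+4U_w$. Suppose that $K$ does not contain $H\cap2^tU_u$. Separation in $H$ gives a hyperplane $H'\subset H$ through $0$ with $K\subset H'+2^tU_u$. Then
$$\sigma\subset H'+(2^t+4)U_u+2U_v\subset H'+4U_v,$$
so $\operatorname{rk}_v\sigma<\dim H$. ∎

The *rank* of $v$ is $\operatorname{rk}_v\sigma_v$. Fix a subspace $H_v$ attaining it. By (8) and Lemma 3, rank is nondecreasing along each branch.

The *age* $t(v)$ is the number of strict ancestors of $v$ that have the same rank as $v$. Each age occurs at most $D+1$ times on a branch. Lemma 3 with $u=w$ gives
$$\nu_w(P)\le5\cdot2^{-t(w)}|P|_w\qquad(P\in H_w).\tag{9}$$
For $t(w)<2$, this follows from (8).

For $w$ of generation $k$, choose $y_w\in B_w$ minimising
$$g_w(y)=\max_{P\in H_w\cap U_w}\operatorname{dist}_w(\mathcal N_yP,H_w).$$
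Let $\pi_w$ be the projection onto $H_w$ that is orthogonal for $|\cdot|_{y_w,r_k}$. This choice of $y_w$ matters only in §6. Both $\pi_w$ and $1-\pi_w$ have norm at most $2$ for $|\cdot|_w$. Therefore
$$|(1-\pi_w)P|_w\le8\nu_w(P),\qquad\nu_w(\pi_wP)\le10\cdot2^{-t(w)}|P|_w.\tag{10}$$

## 4. Finiteness principles on the tree

**Proposition 4.** *We have $[f]\le80\|f\|_{(k_0)}$ for some $k_0=k_0(D)\le\exp(CD\log^2D)$.*

*Proof.* For a set $S$ of data leaves, define $\nu^S_v$ like $\nu_v$, but require fitting only on $S$. Put
$$\nu_v^\ell=\max_{\#S\le(D+1)^\ell}\nu_v^S,\qquad\sigma_v^\ell=\{P:\nu^\ell_v(0,P)\le1\}.$$
If $\nu_v^{\ell+1}(f,P)\le M$, then the following hold.

* **(H1)** There is $P_v$ with $|P_v-P|_v\le M$ and $\nu_c^\ell(f,P_v)\le M$ for every child $c$ of $v$. If $v$ is a data leaf, then $P_v(z_v)=f(z_v)$.
* **(H2)** For each $w\succeq v$ there is $Q$ with $|Q-P|_v\le2M$ and $\nu^\ell_w(f,Q)\le M$.

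To see this, consider the fields below $v$ with input $P$ and cost at most $M$ that fit $f$ on $S$. Their values at $v$ (respectively at $w^-$) form a convex set. Any $D+1$ of these sets with $\#S\le(D+1)^\ell$ intersect. By Helly's theorem they all intersect, which gives (H1) and (H2). In particular, $\sigma_v^{\ell+1}\subset\sigma_w^\ell+2U_v$.

Put $\epsilon=1/(D+1)$ and $\tau=\lceil\log_2(210/\epsilon)\rceil$. We prove the following by induction on $i=0,\dots,D+1$:
$$\text{if }\ell=i(\tau+2)\text{ and }\operatorname{rk}_v\sigma_v^\ell\ge D+1-i,\text{ then }\nu_v\le14(1+\epsilon)^i\nu_v^\ell.\tag{11}$$

For $i=0$ this is vacuous. Let $i\ge1$, $j=D+1-i$ and $\ell'=\ell-\tau-2$, and suppose that $\nu_v^\ell(f,P)\le1$. We construct a field below $v$ with input $P$ from the top down.

Use (H1) for the first $\tau$ generations. Each vertex $u$ that lies $\tau$ generations below $v$ then has an input $R_u$ with $\nu_u^{\ell'+2}(f,R_u)\le1$.

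Below $u$ we maintain two conditions. The increments chosen so far on the current branch have norm at most $14$, and the input $R$ of the current vertex $w$ satisfies $\nu_w^{\ell'}(f,R)\le1+\epsilon$.

If $\operatorname{rk}_w\sigma_w^{\ell'}>j$, the induction hypothesis completes the field below $w$ with cost at most $14(1+\epsilon)^i$.

Otherwise $\sigma_w^{\ell'+1}\subset\sigma_w^{\ell'}\subset H+4U_w$ for some $H$ with $\dim H\le j$. Lemma 3, applied to $\sigma_v^\ell$ and $\sigma_w^{\ell'+1}$, gives
$$H\cap U_u\subset5\cdot2^{-\tau}\sigma_w^{\ell'+1}.$$
By (H2), choose $Q$ with $|Q-R_u|_u\le2$ and $\nu_w^{\ell'+1}(f,Q)\le1$. Then $R-Q\in3\sigma_w^{\ell'}$, so $R-Q=Y+Z$ with $Y\in H$ and $|Z|_w\le12$. Since $|R-R_u|_u\le28$, we have $|Y|_u\le42$. Hence
$$\nu_w^{\ell'+1}(f,R-Z)=\nu_w^{\ell'+1}(f,Q+Y)\le1+210\cdot2^{-\tau}\le1+\epsilon.$$
Choose $P_w$ by (H1), applied with input $R-Z$. Then $|P_w-R|_w\le14$, and both conditions persist. This proves (11).

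For $i=D+1$ the rank condition is automatic. Let $\ell=(D+1)(\tau+2)$ and $k_0=(D+1)^{\ell+1}$. By (7) and Helly's theorem, some $P$ satisfies $\nu_o^\ell(f,P)\le2\|f\|_{(k_0)}$. Thus $[f]\le28e\|f\|_{(k_0)}$. ∎

**Proposition 5.** *We have $[f]\le D^{Cm}\|f\|_{(2^D)}$.*

*Proof.* For real weights $\mu=(\mu_w)$ on the data leaves, put $\langle\mu,f\rangle=\sum_w\mu_wf(z_w)$. Define $\xi_v(\mu)\in\mathcal P^*$ by $P\mapsto\sum_{w\succeq v}\mu_wP(z_w)$. Every field satisfies
$$\sum_w\mu_wP_w(z_w)=\xi_o(P_o)+\sum_{v\ne o}\xi_v(\Delta_v\mathbf P).\tag{12}$$
Let $|\cdot|_v^*$ be the dual norm, and put $c(\mu)=\sum_{v\neq o}|\xi_v|_v^*$. By (12) and Hahn–Banach,
$$[f]=\max\{\langle\mu,f\rangle:\xi_o=0,\ c(\mu)\le1\}.$$

*Step 1: bounded degree.* Call a vertex *coarse* if its generation is a multiple of $2p$. For coarse $w\neq o$, let $w^\uparrow$ be its coarse parent, which lies $2p$ generations above it. Put
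$$c'(\mu)=\sum_{w\ne o\text{ coarse}}|\xi_w|^*_{w^\uparrow}.$$
The triangle inequality and (6) give $c\le c'\le\Lambda^{2p}c$. Choose an extreme point $\mu$ of the compact convex set $\{\xi_o=0,\ c'\le1\}$ with $\langle\mu,f\rangle\ge\Lambda^{-2p}[f]$. Discard all vertices below which $\mu$ vanishes.

Each coarse vertex now has at most $D+1$ coarse children $w_i$. To see this, let $c_i$ be the contribution of $w_i$ and its descendants to $c'(\mu)$. With $D+2$ children, there would be $(a_i)\ne0$ with $\sum a_i\xi_{w_i}=0$ and $\sum a_ic_i=0$. Multiplying $\mu$ below $w_i$ by $1\pm\epsilon a_i$, for small $\epsilon$, would contradict extremality.

We may therefore join each coarse vertex to its coarse children by a tree of height $p$ in which every vertex has at most two children. We work on the resulting binary tree, defining $\xi_u$ by the same formula as before.

*Step 2: random pruning.* Visit the leaves from left to right, starting with $\mu_0=\mu$. The path to the $i$-th leaf divides the leaves into blocks: that leaf itself, and the subtrees hanging off the path. Let $\zeta_1,\dots,\zeta_s\in\mathcal P^*$ be the functionals of these blocks for $\mu_{i-1}$. The polytope
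$$\Big\{a\in[0,\infty)^s:\sum a_j\zeta_j=0,\ \sum a_j=s\Big\}$$
contains $(1,\dots,1)$, and its extreme points have at most $D+1$ nonzero coordinates. Choose a random extreme point $a$ with mean $(1,\dots,1)$. Multiply the weights in block $j$ by $a_j$ to obtain $\mu_i$.

This defines a martingale along which $\xi_o=0$ and supports only shrink. Let $\mu'$ be its final value. In the tree spanned by the support of $\mu'$, each leaf has at most $D$ branching ancestors. So this support has at most $2^D$ elements. By (7) and (12),
$$\langle\mu,f\rangle=\mathbb E\langle\mu',f\rangle\le2\|f\|_{(2^D)}\,\mathbb E\,c'(\mu').\tag{13}$$

*Step 3: the expected cost.* Fix a norm $|\cdot|$ on $\mathcal P^*$ and put $e(u)=\mathbb E|\xi_u(\mu')|$. The sequence $\mathbb E|\xi_u(\mu_i)|$ is nondecreasing. It does not change when the visited leaf is not below $u$, because then $\xi_u$ is multiplied by a nonnegative factor of conditional mean $1$.

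Suppose $u$ has left child $u_1$ and right child $u_2$. Evaluate $\xi_{u_1}=\xi_u-\xi_{u_2}$ just after the last visit below $u_1$. This gives $e(u_1)\le e(u)+|\xi_{u_2}(\mu)|$. Also $e(u_2)\le e(u)+e(u_1)$. Hence
$$e(u_1)+e(u_2)\le3e(u)+2|\xi_{u_2}(\mu)|.$$
An only child has the same value of $e$ as its parent.

Now let $v$ be coarse and not a leaf, and take $|\cdot|=|\cdot|_v^*$. Put $s_v=\sum_{w^\uparrow=v}|\xi_w(\mu)|$. On each of the $p$ binary levels below $v$, the numbers $|\xi_u(\mu)|$ sum to at most $s_v$. Iterating the last inequality gives
$$\sum_{w^\uparrow=v}e(w)\le3^p(e(v)+s_v).$$
Sum over $v$, using $\xi_o=0$ and $|\cdot|_v^*\le4^{-p}|\cdot|^*_{v^\uparrow}$:
$$\mathbb E\,c'(\mu')\le(3/4)^p\,\mathbb E\,c'(\mu')+3^p.$$
So $\mathbb E\,c'(\mu')\le4\cdot3^p$, and (13) gives $[f]\le8\cdot3^p\Lambda^{2p}\|f\|_{(2^D)}$. Since $2^p\le2D$, the proposition follows. ∎

## 5. Linear fields and normalised fields

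For each vertex $u$ there is a linear map $Y\mapsto\Phi_u(Y)$ such that $\Phi_u(Y)$ is a null field below $u$, with input $Y$ and cost at most $D\nu_u(Y)$. To construct it, take a basis of the null space of $\nu_u$ in $\mathcal P$, together with an Auerbach basis of a complement. Each component of $Y$ in this basis has seminorm at most $\nu_u(Y)$. Choose optimal null fields for the basis vectors and extend linearly.

We extend $\Phi_u(Y)$ by zero to a null field $\widehat\Phi_u(Y)$ on the whole tree. For $u\ne o$, its increment at $u$ is $Y+\Delta_u\Phi_u(Y)$. Its increments at strict descendants of $u$ are those of $\Phi_u(Y)$, and all its other increments vanish.

**Proposition 6.** *There is a field fitting $f$ that depends linearly on $f$ and has cost $\lesssim D^{5/2}[f]$.*

*Proof.* Put $M=(1+\sqrt D)[f]$. The Kadec–Snobar theorem [KS] says that a $d$-dimensional subspace of a normed space is the range of a projection of norm at most $\sqrt d$. It applies to seminorms after splitting off the null space.

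Let $\mathcal R$ be such a projection onto $0\oplus\mathcal P$ for $\nu_w$, and define $L_w$ by $(f,L_w)=(1-\mathcal R)(f,0)$. This also equals $(1-\mathcal R)(f,P)$ for every $P$. Thus $L_w$ is linear in $f$, and $\nu_w(f,L_w)\le M$. At data leaves, take $L_w$ to be the constant $f(z_w)$ instead.

Let $\tau=\lceil\log_2(520\Lambda)\rceil$. Call $w$ *young* if $t(w)<\tau$ or $w$ is a leaf, and *old* otherwise. Each branch contains $\lesssim D$ young vertices. Define a field fitting $f$, linear in $f$, by
$$G_w=L_w\quad(w\text{ young}),\qquad G_w=L_w+\pi_w(G_{w^-}-L_w)\quad(w\text{ old}).$$

Put $M_w=M$ for young $w$, and $M_w=(2-2^{\tau-1-t(w)})M$ for old $w$. We claim that there are polynomials $Q_w$, not necessarily linear in $f$, with
$$\nu_w(f,Q_w)\le M_w,\qquad|G_w-Q_w|_w\le24M.$$

For young $w$, take $Q_w=L_w$. For any $w\ne o$, the claim at $w^-$ and the definition of $\nu_{w^-}$ provide $Q'$ with
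$$\nu_w(f,Q')\le M_{w^-}\le2M,\qquad|G_{w^-}-Q'|_w\le26\Lambda M.\tag{14}$$
If $w$ is old, set $Q_w=Q'+\pi_w(G_{w^-}-Q')$. By (10), and since $t(w^-)=t(w)-1$,
$$\nu_w(f,Q_w)\le M_{w^-}+2^{\tau-1-t(w)}M=M_w.$$
Moreover $G_w-Q_w=(1-\pi_w)(L_w-Q')$, which has norm at most $24M$ by (10). This proves the claim.

By (14), $\nu_w(G_{w^-}-L_w)\lesssim M$ for all $w\ne o$. For old $w$, (10) then gives
$$|G_w-G_{w^-}|_w=|(1-\pi_w)(L_w-G_{w^-})|_w\lesssim M.$$
We cancel the increments of $\mathbf G$ at young vertices by setting
$$\mathbf P=\mathbf G+\sum_{u\ne o\text{ young}}\widehat\Phi_u(G_{u^-}-L_u).$$
Each increment of $\mathbf P$ is then a sum of $\lesssim D$ terms, each of norm $\lesssim DM$. So the cost is $\lesssim D^2M$. ∎

**Proposition 7.** *There is a linear map $\mathbf G\mapsto\mathbf P$ on fields such that $\mathbf P-\mathbf G$ is null and the following holds. If $\mathbf G$ has cost at most $M$, then for all $w\ne o$,*
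$$|\Delta_w\mathbf P|_w\le5M,\qquad|\pi_w\Delta_w\mathbf P|_w\le CM\min(1,D^22^{-t(w)}).\tag{15}$$

*Proof.* Let $\tau=\lceil\log_2(40D(D+1))\rceil$. For $w\neq o$, define recursively
$$Z_w=\Delta_w\mathbf G+\sum_{o\ne u\prec w}\Delta_w\Phi_u(Y_u),\qquad Y_w=\begin{cases}-\pi_wZ_w,&t(w)\ge\tau,\\0,&t(w)<\tau.\end{cases}$$
We have $|Z_w|_w\le2M$ by induction. Indeed, if $|Z_u|_u\le 2M$, then by (10) the cost of $\Phi_u(Y_u)$ is at most $20DM2^{-t(u)}$. Along a branch these costs sum to at most $20DM(D+1)2^{1-\tau}\le M$.

Set $\mathbf P=\mathbf G+\sum_{u\ne o}\widehat\Phi_u(Y_u)$. Then
$$\Delta_w\mathbf P=(Z_w+Y_w)+\Delta_w\Phi_w(Y_w),$$
which has norm at most $5M$. This proves the first bound, and also the second when $t(w)<\tau$. When $t(w)\ge\tau$, we have $\pi_w(Z_w+Y_w)=0$, so $|\pi_w\Delta_w\mathbf P|_w\le40DM2^{-t(w)}$. ∎

## 6. From fields to functions

**Proposition 8.** *Let $\mathbf P$ fit $f$ and satisfy (15). On the interior of $B_0$, define*
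$$F=\sum_{\text{leaves }w=(B_0,\dots,B_N)}\theta_{B_1}\cdots\theta_{B_N}\,P_w.\tag{16}$$
*Then $F=f$ on $E$, and $|\nabla^mF|\lesssim D^4M$.*

We use an elementary fact about projections. Let $\Pi$ and $\widetilde\Pi$ be the orthogonal projections onto the same subspace for the Euclidean norms $|P|$ and $|e^AP|$. Then
$$\|\Pi-\widetilde\Pi\|_{\rm op}\le2e^{6\|A\|_{\rm op}}\|[A,\Pi]\|_{\rm op}.\tag{17}$$
Indeed, $G=(e^A)^*e^A$ satisfies $\Pi G(1-\widetilde\Pi)=0$. Hence
$$\Pi-\widetilde\Pi=\Pi(1-\widetilde\Pi)=G^{-1}[G,\Pi](1-\widetilde\Pi).$$
The outer factors have norm at most $e^{2\|A\|_{\rm op}}$. For the middle factor, use $\|[e^A,\Pi]\|_{\rm op}\le e^{\|A\|_{\rm op}}\|[A,\Pi]\|_{\rm op}$.

*Proof of Proposition 8.* Fix $x$ in the interior of $B_0$. An *$x$-vertex* is a vertex all of whose balls contain $x$. Any choice of one ball containing $x$ from each $\mathcal W_k$ gives an $x$-leaf, and only $x$-leaves contribute to (16) near $x$. So the weights in (16) sum to $1$, and $F(x)=f(x)$ if $x\in E$.

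Write $|\cdot|_k=|\cdot|_{x,r_k}$, and $\|\cdot\|_k$ for the corresponding operator norm.

If $v,w$ are $x$-vertices and $w$ has larger generation, then $v$ has a descendant that is an $x$-vertex with the same last ball as $w$. Hence the rank of $v$ is at most the rank of $w$.

Fix a branch $u_0,\dots,u_N$ of $x$-vertices. Divide $\{0,\dots,N\}$ into the maximal intervals on which the rank of $u_k$ is constant. There are at most $D+1$ of them. For $k$ in such an interval $[a,b]$, put $H=H_{u_b}$, and let $\Pi_k$ be the $|\cdot|_k$-orthogonal projection onto $H$. Define
$$\gamma_k=\|(1-\Pi_k)\mathcal N_x\Pi_k\|_k,\qquad\epsilon_k=\gamma_k+\min(1,D^22^{a-k})+2^{k-b}.$$

**Step 1: $\sum_{k=0}^N\epsilon_k\lesssim D^2$.**

It suffices to show $\sum_{k=a}^b\gamma_k\lesssim D$. We may assume $j=\dim H\ge1$.

Let $\omega\in\bigwedge^j\mathcal P$ be the wedge product of a basis of $H$. Let $\widehat{\mathcal N}$ be the derivation induced by $\mathcal N_x$. Expand in an orthonormal basis of $H$. The component of $\widehat{\mathcal N}\omega/|\omega|_k$ orthogonal to $\omega$ then has length equal to the Hilbert–Schmidt norm of $(1-\Pi_k)\mathcal N_x\Pi_k$. Thus
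$$\gamma_k\le|(\widehat{\mathcal N}-d)\omega|_k/|\omega|_k\qquad\text{for every }d\in\mathbb R.$$

Write $\omega=\sum_{0\le i<mD}\omega_i$, where $\widehat{\mathcal N}\omega_i=i\omega_i$. This decomposition is orthogonal for every $k$, and $|\omega_i|_k=c_ir_k^{i-mj}$ with $c_i$ independent of $k$.

Let $d(k)$ be the least $i$ maximising $|\omega_i|_k$. This is a monotone function of $k$, so it has at most $mD$ intervals of constancy. Suppose it equals $d$ on $[k-t,k+t]$, where $t\ge1$. Then $|\omega_i|_k\le4^{-t|i-d|}|\omega_d|_k$ for all $i$, so
$$\gamma_k\le2\sum_{s\ge1}s4^{-ts}\le4^{1-t}.$$
Since always $\gamma_k\le m$, each interval of constancy contributes at most $Cm$ to the sum. This proves Step 1.

**Step 2: $\|\Pi_k-\Pi_{k+1}\|_k\lesssim\epsilon_k$ for $k<N$.**

If $k<b$, apply (1) and (17) with $A=(\log4)(m-\mathcal N_x)$, noting that $\|[\mathcal N_x,\Pi_k]\|_k=\gamma_k$. If $k=b$, then $\epsilon_k\ge1$ and the left side is at most $1+4^m$.

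**Step 3: $|\Pi_k\Delta_v\mathbf P|_k\lesssim\epsilon_kM$ for every $x$-vertex $v$ of generation $k\ge1$.**

If $k\in\{a,b\}$, then $\epsilon_k\ge1$ and (15) suffices. So let $a<k<b$. All $x$-vertices of generations strictly between $a$ and $b$ have rank $\dim H$. Hence $\dim H_v=\dim H$ and $t(v)\ge k-a-1$. By (15), it is enough to prove
$$\|\Pi_k-\pi_v\|_k\lesssim\epsilon_k.\tag{18}$$

Let $\Pi'$ be the $|\cdot|_k$-orthogonal projection onto $H_v$. Choose an $x$-vertex $u\succ v$ with the same last ball as $u_b$, so that $\sigma_u\subset H+4U_u$. By (8) and (9),
$$H_v\cap U_v\subset C\epsilon_k\sigma_v\subset H+C\epsilon_kU_v.$$
For subspaces of equal dimension, $\|\Pi_k-\Pi'\|_k=\|(1-\Pi_k)\Pi'\|_k$, since both are the sine of the largest principal angle. Therefore
$$\|\Pi_k-\Pi'\|_k\lesssim\epsilon_k.\tag{19}$$

Put $h=y_v-x$. We show that both $\partial_h$ and its $|\cdot|_k$-adjoint nearly preserve $H_v$.

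By (19) and the choice of $y_v$, we have $g_v(y_v)\le g_v(x)\lesssim\epsilon_k$. Since $\partial_h=\mathcal N_x-\mathcal N_{y_v}$, this gives
$$\|(1-\Pi')\partial_h\Pi'\|_k\lesssim\epsilon_k.\tag{20}$$

For the adjoint, let $P\in H_v\cap U_v$ and $q(z)=r_k^{-2}h\cdot(z-x)$. Then $\partial_h^*P=J_x(qP)$ by (2). By (8) and (9), there is a null field $(\varphi_w)$ below $v$ with input $P$ and cost at most $\min(1,C\epsilon_k)$. For all $w\succeq v$, it satisfies $|\varphi_w-P|_v\lesssim\epsilon_k$ and $|\varphi_w|_v\le3$.

Consider $\psi_w=J_{z_w}(q\varphi_w)$ for $w\succeq u$. This is a null field below $u$, and we give it the input $J_x(q\varphi_u)$. Its increment at $u$ is $(J_{z_u}-J_x)(q\varphi_u)$. Its other increments are
$$J_{z_w}\big(q(\varphi_w-\varphi_{w^-})\big)+(J_{z_w}-J_{z_{w^-}})(q\varphi_{w^-}).$$
Since $|h|\le2\rho_k$ and $|z_w-x|\le3\rho_k$, we have $|q(z_w)|\le1$ and $r_k|\nabla q|\le1$. By (3) and (7), the cost of $\psi$ is therefore $\lesssim1$.

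Thus $\nu_u(J_x(q\varphi_u))\lesssim1$, and so
$$\operatorname{dist}_k(J_x(q\varphi_u),H)\lesssim2^{k-b}\le\epsilon_k.$$
Also $|J_x(q(\varphi_u-P))|_k\lesssim\epsilon_k$ by (3). Together with (19), these estimates give
$$\|(1-\Pi')\partial_h^*\Pi'\|_k\lesssim\epsilon_k.\tag{21}$$

By (20) and (21), $\|[\partial_h,\Pi']\|_k\lesssim\epsilon_k$. Since $\|\partial_h\|_k\le1$, (1) and (17) with $A=\partial_h$ yield $\|\Pi'-\pi_v\|_k\lesssim\epsilon_k$. With (19), this proves (18).

**Step 4: summable oscillation.**

For $1\le k\le N$, let $\operatorname{osc}_k$ be the maximum of $|P_w-P_{w'}|_k$ over pairs of $x$-leaves with the same ancestor in generation $k-1$. We claim that
$$\operatorname{osc}_k\lesssim M\sum_{l=k}^N4^{k-l}\epsilon_l,\qquad\text{and hence}\qquad\sum_k\operatorname{osc}_k\lesssim D^2M.\tag{22}$$

Fix such a pair and put $R=P_w-P_{w'}$. Let $\Delta_i$ be the increment in generation $i\ge k$ on either branch. Then
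$$\Pi_k\Delta_i=\Pi_i\Delta_i+\sum_{l=k}^{i-1}(\Pi_l-\Pi_{l+1})\Delta_i.$$
Steps 2 and 3, together with $|\cdot|_l\le4^{l-i}|\cdot|_i$ for $l\le i$, give
$$|\Pi_k\Delta_i|_k\lesssim4^{k-i}M\sum_{l=k}^i\epsilon_l.$$
Summing over $i$ bounds $|\Pi_kR|_k$ as required.

For $(1-\Pi_k)R$, let $[a,b]$ be the interval containing $k$. Let $v,v'$ be the ancestors of $w,w'$ in generation $b-1$. Each of $v,v'$ has a child with the same last ball as $u_b$. Restricting $\mathbf P$ to the subtrees of these children shows that
$$\nu_{u_b}(f,P_v)\le5M,\qquad\nu_{u_b}(f,P_{v'})\le5M.$$
Hence $P_v-P_{v'}\in H+40MU_{u_b}$. The remaining increments give $|R-(P_v-P_{v'})|_b\lesssim M$. Thus
$$|(1-\Pi_k)R|_k\lesssim4^{k-b}M\le\epsilon_kM.$$
This proves the first bound in (22). The second follows from Step 1.

**Step 5: differentiation.**

Let $|\alpha|=m$. Expand $\partial^\alpha F(x)$ by assigning each of the $m$ derivatives to one factor in (16). Since $\deg P_w<m$, we need only consider assignments in which some $\theta_{B_k}$ is differentiated. Group them by the largest such $k$.

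For $\beta\ne0$ we have $\sum_{B\in\mathcal W_k}\partial^\beta\theta_B(x)=0$. So in group $k$ we may replace $P_w$ by $P_w-P_{w'}$, where $w'$ is obtained from $w$ by replacing $B_k$ with one fixed ball of $\mathcal W_k$ containing $x$.

A derivative of order $s$ of this difference is at most $\sqrt{m!}\,r_k^{m-s}\operatorname{osc}_k$ in absolute value at $x$. By (5), group $k$ therefore contributes at most
$$\sqrt{m!}\,\operatorname{osc}_k\,r_k^m\Big(\frac1{r_k}+\sum_{i=1}^k\frac\kappa{r_i}\Big)^m\le\sqrt{m!}\,(1+2\kappa)^m\operatorname{osc}_k\lesssim n^{m/2}\operatorname{osc}_k.$$
By (22), $|\partial^\alpha F(x)|\lesssim n^{m/2}D^2M$. Hence $|\nabla^mF(x)|\lesssim n^mD^2M$. Finally $n^m\lesssim D^2$, because $n^{m-1}\le(m-1)!\,D$ and $n\le D$. ∎

## 7. Proof of Theorem 1

First let $E$ be finite. Apply Propositions 7 and 8 to a field of cost $[f]$. This gives an interpolant on the interior of $B_0$ with seminorm $\lesssim D^4[f]$. Propositions 4 and 5 then give the bounds in (a) and (b) on that ball. For (b) we use $m\le D$.

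Starting instead from the field of Proposition 6, we get an interpolant that is linear in $f$. Its seminorm is $\lesssim D^{13/2}[f]\le2D^{13/2}\|f\|_E$, as required in (c).

It remains to pass to $\mathbb R^n$ and to arbitrary nonempty $E$. Choose $E_0\subset E$ whose point evaluations form a basis for the span, in $\mathcal P^*$, of the evaluations at points of $E$. Complete them to a basis of $\mathcal P^*$ by evaluations at the points of a finite set $E_1\subset\mathbb R^n$.

Consider pairs $\iota=(E',B_0)$, where $E_0\subset E'\subset E$, the set $E'$ is finite, and $E'\cup E_1$ lies in the interior of $B_0$. These pairs are directed by inclusion. Let $F_\iota$ be the interpolant of $f|_{E'}$ constructed above.

Subtract from $F_\iota$ the polynomial in $\mathcal P$ that vanishes on $E_0$ and agrees with $F_\iota$ on $E_1$. This polynomial vanishes on $E$, so interpolation, the seminorm and linearity are all preserved.

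Now the values of $F_\iota$ on $E_0\cup E_1$ do not depend on $\iota$. By Taylor's theorem and the seminorm bound, on every compact set the derivatives of $F_\iota$ of order less than $m$ are eventually bounded and equicontinuous. Take the limit along a fixed ultrafilter refining the order filter. The limit extends $f$ and obeys the same seminorm bound. In case (c), it is linear in $f$. ∎

## 8. Proof of Theorem 2

In this section, the constants $c_m,C_m>0$ depend only on $m$. For a set $S$ of coordinates, write $z^S=\prod_{i\in S}z_i$ and $\partial^S=\prod_{i\in S}\partial_i$.

### Proof of (a)

Write points as $(t,y)\in\mathbb R\times\mathbb R^{n-1}$. Let $S_1,\dots,S_K$ be the $(m-1)$-element sets of $y$-coordinates, so that $K=\binom{n-1}{m-1}\ge c_mD$. Put $\delta_j=(4k)^{-j}$ and $\eta=\delta_{K+1}/(2\sqrt{mK})$. Define
$$E=\{(i\delta_j,\eta\mathbf 1_V):1\le j\le K,\ 0\le i\le\delta_j^{-1},\ V\subset S_j\},$$
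where $i$ is an integer. Set $f=\eta^{m-1}\delta_j$ when $V=S_j$ and $i$ is odd, and $f=0$ otherwise. We show that $\|f\|_E\ge\sqrt K/2$ and $\|f\|_{(k)}\le C_m$. Rescaling $f$ then proves (a).

*Every interpolant is large.* Let $F$ interpolate $f$. We may assume $\|F\|\le\sqrt K$. Put $h_j(t)=\partial^{S_j}F(t,0)$.

The mixed difference quotient of $F$ over the points $(i\delta_j,\eta\mathbf 1_V)$, $V\subset S_j$, is the average of $\partial^{S_j}F$ over the cube they span. So $h_j(i\delta_j)$ is within $\sqrt m\,\eta\|F\|\le\delta_j/4$ of $\delta_j$ for odd $i$, and of $0$ for even $i$. Thus $\int_0^1|h_j'|\ge1/2$. Since $\sum_j|h_j'|^2\le\|F\|^2$ almost everywhere, we get $K/2\le\sqrt K\|F\|$.

*Any $k$ points have a small interpolant.* Choose at most $k$ points of $E$, and let $Z$ be the set of their first coordinates. The $\delta_{j+1}$-neighbourhood of $Z$ has measure at most $\delta_j/2$.

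For each $t\in Z$ that is an odd multiple of $\delta_j$, let $g_j$ rise from $0$ to $\delta_j$ on $[t-\delta_j,t]$ and return to $0$ on $[t,t+\delta_j]$. Set $g_j=0$ elsewhere. By the measure bound, we can arrange that $|g_j'|\le2$ and that $g_j'$ vanishes outside
$$\{t:\delta_{j+1}<\operatorname{dist}(t,Z)\le\delta_j\}.$$
These sets are disjoint, so $\sum_j|g_j'|\le2$ almost everywhere.

Let $\phi$ be a smooth probability density supported in $[-1,1]$. Put $\varrho(y)=(\sum_ly_l^{2m})^{1/(2m)}$ and
$$u_j(t,y)=\int g_j(t+s\varrho(y))\phi(s)\,ds,\qquad F=\sum_jy^{S_j}u_j.$$
At the chosen points, $\varrho\le2\eta\le\delta_{K+1}$. Hence $u_j=g_j(t)$ and $F=f$ there.

For $1\le i\le m$, the tensor $\nabla^i\sum_ly_l^{2m}$ is diagonal. Where $\varrho=1$, its squared norm is at most $C_m\sum_l y_l^{2(2m-i)}\le C_m$. By the chain rule and homogeneity, $|\nabla^i\varrho|\le C_m\varrho^{1-i}$.

Now differentiate $u_j$, placing one derivative on $g_j$ and the rest on the kernel. For $y\ne0$ this gives
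$$\sum_j|\nabla^iu_j|\le C_m\varrho^{1-i}\qquad(1\le i\le m).$$
Also $|\nabla^iy^{S_j}|\le C_m\varrho^{m-1-i}$ for $i<m$, and $\nabla^my^{S_j}=0$. Hence $|\nabla^mF|\le C_m$ off the line $y=0$.

For $|\alpha|<m$, the same estimates give $\partial^\alpha F=\sum_j(\partial^\alpha y^{S_j})g_j(t)+O(\varrho^{m-|\alpha|})$. So these derivatives extend continuously across the line. It follows that $F\in C^{m-1,1}(\mathbb R^n)$ and $\|F\|\le C_m$. ∎

### Proof of (b)

We adapt the net argument of Johnson, Lindenstrauss and Schechtman [JLS] for Lipschitz extension.

Define $\epsilon$ by $\epsilon^m=c\,n^{-(m-1)/8}$, where $c=c(m)>0$ is small. Let $E$ be a maximal $\epsilon$-separated subset of $B(0,2)$. Let $T$ be a linear extension operator for $E$, of norm $A$. Since $D\le C_mn^{m-1}$, it suffices to prove $A\ge c_mn^{(m-1)/8}$. We may assume $A\le n^{(m-1)/8}$.

We need two estimates. The first is
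$$\|f\|_E\le C_m\epsilon^{-m}n^{(m-1)/4}\max_E|f|.\tag{23}$$
To prove it, interpolate with disjointly supported bumps $\chi(|z-x|^2/\epsilon^2)$, $x\in E$. The tensor $\nabla^{m-1}\chi(|z|^2)$ is a sum of at most $C_m$ permuted terms of the form $\chi^{(i)}(|z|^2)\,z^{\otimes a}\otimes I^{\otimes b}$, with $a+2b=m-1$. Each term is $C_mn^{b/2}$-Lipschitz, which gives (23).

The second estimate is
$$F|_E=0\quad\Longrightarrow\quad|F|\le C_m\epsilon^m\|F\|\ \text{ on }B(0,1).\tag{24}$$
Let $|x|\le1$, $R=4m^2\epsilon\le1$, $P=J_xF$ and $s=\max_{B(x,R)}|P|$. Every point of $B(x,R)$ is within $2\epsilon$ of a point of $E\cap B(x,R)$, and at such points $|P|\le C_mR^m\|F\|$. Kellogg's form of Markov's inequality [K] gives $|\nabla P|\le m^2s/R$ on $B(x,R)$, in every dimension. Thus $s\le C_mR^m\|F\|+s/2$, which proves (24).

Let $\zeta$ be a random vector with independent coordinates, each of density $\sqrt n\cos^2(\pi\sqrt n\,t/2)$ on $|t|\le n^{-1/2}$. Then $|\zeta|\le1$. Let $S$ range over the $L=\binom nm$ sets of $m$ coordinates. Integration by parts gives
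$$\lambda_S(F):=\mathbb E\,\partial^SF(\zeta)=\mathbb E[F(\zeta)s_S(\zeta)],\qquad s_S(\zeta)=\prod_{i\in S}\pi\sqrt n\tan(\pi\sqrt n\,\zeta_i/2).$$
Moreover $\mathbb E\,s_S^2=(\pi^2n)^m\le C_mL$. We estimate
$$\Sigma=\sum_S\lambda_S\big(T(z^S|_E)\big)$$
from below and from above.

Put $p_\zeta(z)=\sum_Ss_S(\zeta)z^S$. Since $\lambda_S(z^S)=1$, linearity of $T$ gives
$$\Sigma-L=\mathbb E\big[(T(p_\zeta|_E)-p_\zeta)(\zeta)\big].$$
Also $\mathbb E\|p_\zeta\|\le C_m(\sum_S\mathbb E\,s_S^2)^{1/2}\le C_mL$. By (24), $|\Sigma-L|\le C_m(A+1)\epsilon^mL$. If $c$ is small enough, it follows that $\Sigma\ge L/2$.

Next write $(\lambda_S(Tf))_S=\sum_{x\in E}f(x)a_x$, with $a_x\in\mathbb R^L$. Since $\sum_S|\partial^SF|^2\le n\|F\|^2$ almost everywhere, (23) gives
$$\Big|\sum_xf(x)a_x\Big|\le A'\max_E|f|,\qquad A'=C_mA\,\epsilon^{-m}n^{(m+1)/4}.$$
By duality, $\sum_x|a_x\cdot g|\le A'|g|$ for all $g\in\mathbb R^L$. Averaging over a standard Gaussian vector $g$ yields $\sum_x|a_x|\le2A'\sqrt L$. Therefore
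$$\frac L2\le\Sigma=\sum_xa_x\cdot(x^S)_S\le2^{m+1}A'\sqrt L.$$
Since $L\ge c_mn^m$, we conclude that $A\ge c_m\epsilon^mn^{(m-1)/4}\ge c_mn^{(m-1)/8}$. ∎
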